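\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\ov}{\overline}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}

\begin{document}

\title{Compact pseudoconvex manifolds without complex collars}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\ov X$ be a compact complex manifold with smooth pseudoconvex boundary. By a theorem of Catlin, its complex structure extends across the boundary near each boundary point. We prove that in every dimension $n\ge2$ a global extension may fail to exist, even if $X$ is Stein and the boundary is strictly pseudoconvex outside one compact curve. We also construct examples that contain no compact curve at all.
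\end{abstract}

\maketitle

\section{Introduction.}

Let $\ov X$ be a compact complex manifold with boundary, of dimension $n$. This means a compact connected $C^\infty$ manifold of real dimension $2n$, with interior $X$ and boundary $bX$, together with an almost complex structure $J$ that is smooth up to $bX$ and has vanishing Nijenhuis tensor. A \emph{collar} of $\ov X$ is an $n$-dimensional complex manifold $X'$ without boundary together with a $C^\infty$ embedding $\ov X\to X'$ that is holomorphic on $X$.

Hill \cite{Hi} showed that, in the presence of pseudoconcavity, $J$ need not extend across $bX$ even locally. Local extensions exist if $bX$ is strictly pseudoconvex (Hanges and Jacobowitz \cite{HJ}), and in fact whenever $bX$ is pseudoconvex (Catlin \cite{Ca}). The remaining question, formulated by Hill and Nacinovich \cite{HN1}, is when the local extensions can be assembled into a collar. This is possible for strictly pseudoconvex boundaries (\cite{HN1}, \cite{HN2}; cf.\ \cite{O2}, \cite{He}), and Cho \cite{Ch} proved it for compact pseudoconvex boundaries of finite type. To our knowledge, it has not been decided whether pseudoconvexity alone suffices.

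In this paper we show that it does not. The proof has two steps. We first take a double cover of a pseudoconvex domain fibered over an elliptic curve, with a branch locus that is smooth, but not analytic, at the boundary. We then show that in a collar the compact curves of the boundary would move in a holomorphic family, and that such a family would continue the branch locus analytically.

We use the following conventions. A map defined on an open subset of $\ov X$ is called holomorphic if it is $C^\infty$ up to the boundary and holomorphic in the interior. For a real function $f$ we denote by $Lf$ its complex Hessian. For a $(1,0)$-form $\eta$ we denote by $|\eta|^2$ the hermitian form $\xi\mapsto|\eta(\xi)|^2$. We call $\ov X$ (strictly) pseudoconvex at a boundary point if, for a defining function $\rho$ that is negative on $X$, the form $L\rho$ is nonnegative (positive) on the complex tangent space of $bX$ at this point.

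The first theorem shows that the results quoted above can be destroyed by a single curve of weakly pseudoconvex points.

\begin{theorem}\label{T1}
For every $n\ge2$ there is a compact pseudoconvex manifold $\ov X$ of dimension $n$ such that
\begin{itemize}
\item[(i)] $X$ is Stein and carries a K\"ahler metric that is smooth up to $bX$;
\item[(ii)] $bX$ contains a compact complex curve $C$ of genus $2$ and is strictly pseudoconvex at all points outside $C$;
\item[(iii)] $\ov X$ has no collar.
\end{itemize}
\end{theorem}

The example is explicit. It belongs to a family $\ov X_\phi$ depending on a function $\phi$ holomorphic in a plane sector, and $\ov X_\phi$ has a collar if and only if $\phi$ continues holomorphically across the vertex (Proposition~\ref{Criterion}).

The second theorem shows that excluding compact curves does not help.

\begin{theorem}\label{T2}
For every $n\ge2$ there is a compact pseudoconvex manifold $\ov X$ of dimension $n$ such that
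\begin{itemize}
\item[(i)] every holomorphic map from a closed connected complex manifold to $\ov X$ is constant;
\item[(ii)] $X$ is Stein if $n\ge4$;
\item[(iii)] $\ov X$ has no collar, and $J$ does not even extend across $bX$ as an integrable almost complex structure of class $C^{1,1}$.
\end{itemize}
\end{theorem}

A real analytic CR manifold always embeds as a generic submanifold of some complex manifold \cite{AF}. In the smooth category, an obstruction for Levi flat structures with a Reeb component was found by Barrett \cite{B}. We obtain examples among boundaries of Stein manifolds.

\begin{corollary}
The boundaries of the manifolds in Theorems~\ref{T1} and~\ref{T2} are locally CR embeddable in $\C^n$, but have no smooth CR embedding into any complex manifold of dimension $n$.
\end{corollary}

We do not decide whether $X$ in Theorem~\ref{T2} can be Stein for $n=2,3$, or whether there is an example whose boundary contains no holomorphic disc.

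Several ingredients of the constructions are classical. The domain of Section~3 is a version over a compact curve of the worm of Diederich and Forn\ae ss \cite{DF}, and the punctured discs used there come from a product structure of the kind found by Ohsawa \cite{O1}. The domain used for Theorem~\ref{T2} combines Grauert's flat bundles \cite{G} with Jouanolou's matrices of rank one \cite{J}. Passing from rational to irrational holonomy by approximation is a standard device in small divisor problems; Ueda \cite{U} used it for neighborhoods of curves.

\section{Construction of double covers.}

All our examples come from one construction. Let $E=\C/(\Z+i\Z)$, and put
$$a_1=0,\quad a_2=\tfrac12,\quad a_3=\tfrac i2,\quad a_4=\tfrac{1+i}2,\qquad z_j=z-a_j,\qquad \Delta_j=\{|z_j|<\tfrac18\}.$$
Let $m=2$ or $m=4$. We fix a double cover $R\to E$ branched exactly at $a_1,\dots,a_m$, and write it over $\Delta_j$ as $y_0^2=z_j$.

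Let $z:Z\to E$ be a holomorphic submersion of an $n$-dimensional complex manifold. Let $\ov D=\{\rho_0\le0\}\subset Z$ be a compact pseudoconvex domain with smooth defining function $\rho_0$, and assume that $z|_{bD}$ is also a submersion. Then $\ov D\to E$ is a smooth fiber bundle. We cover $\ov D$ by finitely many holomorphic charts of the form $(z,x)$.

For $j=1,\dots,m$ let $\phi_j$ be a holomorphic function on $\ov D_j=\ov D\cap z^{-1}(\Delta_j)$ with $|\phi_j|<\frac1{16}$. We define a space $\ov Y_\phi$ with a projection $\Pi:\ov Y_\phi\to\ov D$ as follows. Over the complement of the discs $\{|z_j|\le\frac1{16}\}$ it is the fiber product $\ov D\times_E R$. Over $\Delta_j$ it is
\begin{equation}\label{cover}
\left\{(q,y)\in\ov D_j\times\C:\ y^2=z_j(q)-\phi_j(q)\right\}.
\end{equation}
On the overlap the two are identified by $y=y_0(1-\phi_j/z_j)^{1/2}$, with the principal branch of the root. Functions on $\ov D$ and their pullbacks under $\Pi$ will be denoted by the same letters.

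\begin{proposition}\label{Cover}
If the $C^1$ norms of the $\phi_j$ are small enough, then the following hold.
\begin{itemize}
\item[(i)] $\ov Y_\phi$ is a compact pseudoconvex manifold with defining function $\rho_0$, and $\Pi$ is a finite holomorphic map.
\item[(ii)] The functions $(y,x)$ near the ramification locus $\{y=0\}$, and $(z,x)$ outside it, are holomorphic coordinates up to the boundary.
\item[(iii)] There is a diffeomorphism $\ov Y_\phi\to\ov Y_0$. The complex structure that it induces on $\ov Y_0$ depends continuously, in the $C^\infty$ topology, on $\phi$ and on the charts $(z,x)$.
\end{itemize}
\end{proposition}

\begin{proof}
For small $\phi_j$ the functions $(z_j-\phi_j,x)$ are still coordinates, and $z_j-\phi_j$ is still a submersion on $bD\cap\ov D_j$. The first fact gives (ii). The second shows that $(y^2-z_j+\phi_j,\rho_0)$ is a submersion to $\C\times\mathbb R$ at points over $bD$. Hence \eqref{cover} is a manifold with boundary and $\rho_0$ is a defining function for it. Its Levi form is the pullback of the Levi form of $bD$. The cover is connected because it is ramified. This proves (i).

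For (iii) we fix smooth trivializations $\ov D_j\cong\Delta_j\times\ov F$ and a function $\chi\in C_0^\infty(\Delta_j)$ equal to $1$ on $\{|z_j|\le\frac1{16}\}$. The map $H$ that replaces $z_j$ by $z_j-\chi\phi_j$ and keeps the $\ov F$-component is a diffeomorphism of $\ov D$, equal to the identity outside the $\ov D_j$. It lifts to a diffeomorphism $\ov Y_\phi\to\ov Y_0$ by
$$y_0=y\left(\frac{z_j-\chi\phi_j}{z_j-\phi_j}\right)^{1/2},$$
where the fraction equals $1$ near the ramification locus and is close to $1$ everywhere. The coordinates in (ii) become $(y_0,x\circ H^{-1})$ and $(z,x)\circ H^{-1}$, which depend continuously on the data.
\end{proof}

\section{Stein manifolds with one boundary curve.}

In this section $m=2$ and $Z=E\times\C^{n-1}$. We write $v=(w,u)\in\C\times\C^{n-2}$ for the second variable and put $\theta=2\pi\Im z$. The function $e^{i\theta}$ is well defined on $E$, and
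$$\rho_0=|v|^2-2\Re\left(we^{-i\theta}\right)$$
defines a bundle $\ov D$ of unit balls with centers $(e^{i\theta},0)$. Its boundary contains $E\times\{0\}$, and $|w|\le2$ on $\ov D$.

On $\ov D\setminus\{v=0\}$ we have $\Re(we^{-i\theta})>0$. There we define
$$\gamma=\arg\left(we^{-i\theta}\right)\in\left(-\tfrac\pi2,\tfrac\pi2\right),\qquad \eta=\frac{dw}{w}-2\pi\,dz,$$
\begin{equation}\label{Phi}
\Phi=\log\frac{|v|^2}{2\Re(we^{-i\theta})}=\log|v|^2-\log|w|-\log(2\cos\gamma).
\end{equation}
Locally $\gamma=\Im(\log w-2\pi z)$, so $\gamma$ is pluriharmonic and $\partial\gamma=\eta/2i$. Since $(-\log\cos)''\ge1$, we get
\begin{equation}\label{LPhi}
L\Phi\ge\tfrac14|\eta|^2.
\end{equation}
As $\Phi$ is a defining function along the dense subset $bD\setminus\{v=0\}$ of $bD$, the domain $\ov D$ is pseudoconvex.

On $\ov D_1$ the variable $w$ stays in the closed sector
$$S=\left\{|w|\le2,\ |\arg w|\le\tfrac{3\pi}4\right\}.$$
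Let $\phi\in C^\infty(S)$ be holomorphic in the interior of $S$ and small in $C^1$. We apply Proposition~\ref{Cover} with $\phi_1=\phi(w)$ and $\phi_2=0$, and denote the result by $\ov Y$. The set $C=\{v=0\}\subset bY$ is a double cover of $E$ branched at two points, hence a curve of genus $2$. We now shrink $\ov Y$ in order to remove the weakly pseudoconvex points outside $C$.

\begin{proposition}\label{Stein}
There is a smooth function $\Psi\ge|v|^2$ on $\ov Y$ such that for small $\delta>0$
\begin{equation}\label{X}
\ov X_\phi=\left\{\rho_0+|v|^2\left(e^{\delta\Psi}-1\right)\le0\right\}\subset Y\cup C
\end{equation}
is a compact pseudoconvex manifold with properties (i) and (ii) of Theorem~\ref{T1}.
\end{proposition}

\begin{proof}
Let $\psi$ be the product of $|y|^2$, the square of a cutoff function equal to $1$ near the ramification locus, and a small positive constant. By Proposition~\ref{Cover}(ii), the form
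$$\omega=|dz|^2+|dv|^2+L\psi$$
is positive definite on $\ov Y$, so it is a K\"ahler metric. We choose $0<\epsilon\le\frac1{10}$ with $\omega-2\epsilon|\partial\psi|^2>0$ and put
$$\Psi=|v|^2+\epsilon|w|^2\psi.$$
The mixed terms of $L(\epsilon|w|^2\psi)$ are bounded by $2\epsilon|w||dw||\partial\psi|\le\frac12|dw|^2+2\epsilon^2|w|^2|\partial\psi|^2$. Therefore
$$L\Psi\ge\tfrac12|dv|^2+\epsilon|w|^2\left(L\psi-2\epsilon|\partial\psi|^2\right).$$
From $2\pi|w||dz|\le|dw|+2|\eta|$ and $|w|\le2$ we obtain
$$|w|^2\left(|dz|^2+|dv|^2\right)\le5\left(|dv|^2+|\eta|^2\right).$$
Combining the last two inequalities, we find that on $\ov Y\setminus C$
\begin{equation}\label{LPsi}
L\Psi+\tfrac12|\eta|^2\ge\epsilon|w|^2\left(\omega-2\epsilon|\partial\psi|^2\right)>0.
\end{equation}
By \eqref{LPhi} and \eqref{LPsi}, the function $\Phi_\delta=\Phi+\delta\Psi$ is strictly plurisubharmonic on $\ov Y\setminus C$ for $0<\delta\le\frac12$.

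We place $\ov Y$ in a slightly larger smooth manifold and extend $\rho_0$, $v$ and $\psi$ smoothly, with $\rho_0>0$ outside $\ov Y$ and $\psi\ge0$. The function in \eqref{X} is at least $\rho_0$, is strictly larger than $\rho_0$ where $v\ne0$, and tends to $\rho_0$ in $C^1$ as $\delta\to0$. So for small $\delta$ it defines a smooth domain $\ov X_\phi\subset Y\cup C$ that is diffeomorphic to $\ov Y$ and has $C$ in its boundary.

Outside $C$ this domain has the defining function $\Phi_\delta$. Its boundary is therefore strictly pseudoconvex outside $C$, and pseudoconvex everywhere by continuity. Finally, $-1/\Phi_\delta-\log|w|$ is a strictly plurisubharmonic exhaustion function of $X_\phi$, so $X_\phi$ is Stein.
\end{proof}

We fix such a $\delta$. Although $\ov X_\phi$ lies on one side of a hypersurface through $C$, the rotation of the balls makes holomorphic functions near $C$ rigid.

\begin{proposition}\label{Rigidity}
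Let $f$ be holomorphic on a neighborhood of $C$ in $\ov X_\phi$. Then $f=F(v)$ near $C$, where $F$ is holomorphic in a neighborhood of $0$ in $\C^{n-1}$.
\end{proposition}

\begin{proof}
We may assume that the neighborhood is connected and that $f$ is bounded. We first find homogeneous polynomials $P_k$ of degree $k$ such that, for every $N$,
\begin{equation}\label{Taylor}
f=\sum_{k<N}P_k(v)+O\left(|v|^N\right).
\end{equation}
Suppose that $g=f-\sum_{k<N}P_k(v)$ vanishes to order $N$ on $C$. In the coordinates $(\xi,v)$, where $\xi=z$ or $\xi=y$, the Cauchy--Riemann equations give
$$g=\sum_{|\nu|=N}g_\nu(\xi)v^\nu+O\left(|v|^{N+1}\right)$$
with holomorphic coefficients $g_\nu$. Since there are no terms of lower order, the $g_\nu$ do not depend on the choice of $\xi$. They are thus holomorphic functions on $C$, and hence constants. This proves \eqref{Taylor} by induction.

Now consider the map
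$$\iota(w,\lambda,\zeta)=\left(\frac{\log w-\zeta}{2\pi},\ w,\ w\lambda\right)\in E\times\C\times\C^{n-2}$$
for $0<|w|<r$, $|\zeta|<1$ and $\lambda$ in the unit polydisc of $\C^{n-2}$. It is single valued, because a change of the branch of $\log w$ changes the first component by an element of $i\Z$. It is also locally biholomorphic. On its image $\gamma=\Im\zeta$, so \eqref{Phi} gives $\Phi\le\log|w|+\mathrm{const}$. Hence, for small $r$, all points of $\ov Y$ above the image of $\iota$ belong to $X_\phi$ and to the domain of $f$.

Let $f_1,f_2$ be the values of $f$ at the two points, possibly coinciding, above $\iota(w,\lambda,\zeta)$. For fixed $\lambda$ and $\zeta$, the functions $f_1+f_2$ and $(f_1-f_2)^2$ are bounded and holomorphic on the punctured disc $0<|w|<r$, so they extend across $w=0$. By \eqref{Taylor} the second one vanishes to infinite order at $0$. Therefore $f_1=f_2$, and \eqref{Taylor} now gives
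\begin{equation}\label{series}
f_1=f_2=\sum_{k\ge0}P_k(1,\lambda)w^k,\qquad 0<|w|<r.
\end{equation}
By the Cauchy inequalities in $w$ and $\lambda$, all coefficients of $P_k$ are bounded by $r^{-k}\sup|f|$. So $F=\sum P_k$ converges near $0$. By \eqref{series}, $f=F(v)$ on an open set that meets every neighborhood of $C$. The identity theorem, applied in a small connected neighborhood of $C$, completes the proof.
\end{proof}

\section{Families of compact curves.}

We need two facts about deformations of curves. The first is the existence of a universal family (Douady \cite{D}; for the description of its points see Namba \cite{N}).

\begin{proposition}\label{Douady}
Let $C$ be a smooth compact connected curve with normal bundle $N$ in a complex manifold $X'$. There are a germ of a complex space $(B,0)$ and a family $\mathcal C\subset B\times X'$ of smooth compact curves $C_\beta$, $\beta\in B$, with central fiber $C$, such that
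\begin{itemize}
\item[(i)] every flat deformation of $C$ in $X'$ over a germ of a complex space is induced by a unique morphism to $B$; in particular, the Zariski tangent space $T_0B$ is $H^0(C,N)$;
\item[(ii)] $\beta\mapsto C_\beta$ is a homeomorphism onto a $C^1$ neighborhood of $C$ in the set of smooth compact complex curves of $X'$.
\end{itemize}
\end{proposition}

The second fact concerns maps to $E$. For a smooth map $g$ with values in $E$ we write $\ov\partial g$ for the $(0,1)$-part of $g^*dz$.

\begin{lemma}\label{Maps}
Let $p:\mathcal C\to B$ be a holomorphic family of compact Riemann surfaces over a ball, and let $g:\mathcal C\to E$ be smooth. Then the classes
$$\sigma(\beta)=\left[\ov\partial\left(g|_{C_\beta}\right)\right]\in H^1(C_\beta,\OO)$$
form a holomorphic section of a vector bundle on $B$, and $\sigma(\beta)$ depends only on the homotopy class of $g|_{C_\beta}$. If $\sigma\equiv0$, there is a smooth function $f:\mathcal C\to\C$ such that $g-f:\mathcal C\to E$ is holomorphic.
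\end{lemma}

\begin{proof}
The genus of $C_\beta$ is constant. By Grauert's base change theorem \cite[Ch.~III]{BS}, the sheaf $R^1p_*\OO$ is therefore locally free, with fibers $H^1(C_\beta,\OO)$. Since $B$ is Stein, $H^1(\mathcal C,\OO)=H^0(B,R^1p_*\OO)$. Under this identification $\sigma$ is the Dolbeault class of $\ov\partial g$. If it vanishes, then $\ov\partial g=\ov\partial f$ for a smooth function $f$. Finally, homotopic maps to $E$ differ by a function with values in $\C$, so they define the same class.
\end{proof}

\section{Nonexistence of collars.}

We begin with the manifolds of Section~3.

\begin{proposition}\label{Criterion}
The manifold $\ov X_\phi$ has a collar if and only if $\phi$ extends holomorphically to a neighborhood of $0$.
\end{proposition}

\begin{proof}
If $\phi$ extends, then for small $r$ the formulas of Section~2 define a smooth double cover of the open set $D\cup(E\times\{|v|<r\})$. It contains $\ov X_\phi$ by \eqref{X}, so it is a collar.

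Conversely, let $X'$ be a collar. The main point is the following lemma.

\begin{lemma}\label{Extension}
The maps $v$ and $z$ extend holomorphically to a neighborhood of $C$ in $X'$.
\end{lemma}

\begin{proof}
We first extend $v$ and $z$ as smooth maps. The forms $\ov\partial v$ and $\ov\partial z$ vanish on $\ov X_\phi$, and hence to infinite order along $C$. The differential $dv$ trivializes the normal bundle $N$, so $\dim H^0(C,N)=n-1$.

Let $(\xi,\nu)$ be holomorphic coordinates of $X'$ in which $C=\{\nu=0\}$. The Taylor series of $v$ in $\nu,\ov\nu$ does not involve $\ov\nu$, and its coefficients are holomorphic in $\xi$. So for each $k$ the map $v$ defines a morphism from the $k$-th infinitesimal neighborhood $C^{(k)}$ of $C$ in $X'$ to the $k$-th infinitesimal neighborhood $0^{(k)}$ of $0$ in $\C^{n-1}$. Locally $(\xi,v)$ identifies $C^{(k)}$ with $C\times0^{(k)}$. We have thus obtained a flat deformation of $C$ in $X'$ over $0^{(k)}$.

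By Proposition~\ref{Douady}(i), this deformation is induced by a morphism $0^{(k)}\to B$. For $k\ge1$ the morphism is bijective on tangent spaces, so the corresponding homomorphism
$$\OO_{B,0}/\mathfrak m^{k+1}\longrightarrow\C[v]/(v)^{k+1}$$
is surjective. Letting $k\to\infty$, we see from the Hilbert--Samuel function that $\dim B\ge n-1=\dim T_0B$. Hence $B$ is smooth of dimension $n-1$.

Since $N$ is trivial, the projection $\mathcal C\to X'$ has bijective differential along the central fiber, and it is injective on that fiber. After $B$ is shrunk to a small ball, it identifies $\mathcal C$ with a neighborhood $U$ of $C$. We obtain a proper holomorphic submersion $p:U\to B\subset\C^{n-1}$ with $p^{-1}(0)=C$.

We apply Lemma~\ref{Maps} to the smooth extension of $z$. The section $\sigma$ vanishes to infinite order at $0$, and therefore identically. Hence $G=z-f$ is holomorphic on $U$ for some smooth function $f$, and it follows that $f$ is holomorphic on $U\cap\ov X_\phi$. By Proposition~\ref{Rigidity},
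$$f=F(v),\qquad p=P(v)$$
near $C$ in $\ov X_\phi$, with $F$ and $P$ holomorphic near $0$. The matrix $P'(0)$ is invertible because $p$ is a submersion. The required extensions are $P^{-1}\circ p$ and $G+F\circ P^{-1}\circ p$.
\end{proof}

We keep the letters $v,z$ for the holomorphic extensions. Let $q\in C$ be the ramification point above $\Delta_1$. It is a nondegenerate critical point of $z|_C$. So on each nearby fiber of $v$ the map $z$ has exactly one critical point near $q$, and the critical value is a holomorphic function $h(v)$ near $v=0$.

For small $w>0$, consider the ramification point above $z=\phi(w)$, $v=(w,0)$. At this point $|\gamma|<\pi/8$, so it lies in $X_\phi$ by \eqref{Phi}. It tends to $q$ as $w\to0$. In the coordinates $(y,v)$ we have $z=y^2+\phi(w)$, so it is a critical point of $z$ on its fiber, with critical value $\phi(w)$. Thus $\phi(w)=h(w,0)$ for small $w>0$, and $h(\cdot,0)$ is the required continuation of $\phi$.
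\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
Take
$$\phi(w)=\epsilon\exp\left(-w^{-1/2}\right)$$
with small $\epsilon>0$. Since $|\arg w^{-1/2}|\le3\pi/8$ on $S$, this function is smooth on $S$ and vanishes to infinite order at $0$. It is not identically zero, so it has no holomorphic extension across $0$. By Propositions~\ref{Stein} and~\ref{Criterion}, the manifold $\ov X_\phi$ has all the required properties.
\end{proof}

For Theorem~\ref{T2} we use a different domain. For $\alpha\in[0,1]$ let $T_\alpha\to E$ be the quotient of $\C\times\C^*$ by the relations
$$(z,t)\sim(z+1,t)\sim\left(z+i,e^{2\pi i\alpha}t\right).$$
The function $s=\log|t|$ is well defined and pluriharmonic on $T_\alpha$. Over $\Delta_j$ we use the coordinate $t$ given by the disc centered at $a_j\in\C$.

Let $\wp:E\to\PP^1$ be the Weierstrass function; we regard its values as lines in $\C^2$. Let $Z_\alpha$ be the set of pairs $([z,t],A)$, where $A$ is a $2\times(n-2)$ matrix all of whose columns lie in the line $\wp(z)$. It is a vector bundle of rank $n-2$ over $T_\alpha$. We put
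$$\begin{array}{lll}
w=A_{11}+A_{22},&\rho_0=|A|^2+s^2-2\Re w&\quad\text{if } n\ge4,\\[2pt]
w=0,&\rho_0=|A|^2+s^2+2s&\quad\text{if } n=2,3.
\end{array}$$
The function $\rho_0$ is plurisubharmonic. For $n\ge4$ the linear function $w$ is nonzero on every fiber of $Z_\alpha\to T_\alpha$. So in all cases the fiber of $\ov D=\{\rho_0\le0\}$ over a point of $E$ is the product of a ball in the variables $(A,s)$ with a circle. Hence $\ov D$ satisfies the assumptions of Section~2.

On each $\ov D_j$ we have
\begin{equation}\label{bound}
\left|t^ke^{-k^2w}\right|\le e^{1/2},\qquad k=0,1,2,\dots
\end{equation}
Indeed, for $n\ge4$ we have $\Re w\ge s^2/2$ and $ks-k^2s^2/2\le1/2$, while for $n=2,3$ we have $s\le0$. Let $\mathcal S$ be the Fr\'echet space of rapidly decreasing sequences $c=(c_k)_{k\ge0}$, and let
$$\mathcal P=\left\{(\alpha,c)\in(0,1)\times\mathcal S:\ \sum\left(1+k^2\right)|c_k|<\epsilon\right\}.$$
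We take $m=4$ and
$$\phi_1=\sum_{k\ge0}c_kt^ke^{-k^2w},\qquad\phi_2=\epsilon t,\qquad\phi_3=\phi_4=0.$$
By \eqref{bound} the series converges on $\ov D_1$ together with all its derivatives. We fix $\epsilon>0$ so small that Proposition~\ref{Cover} applies for all $(\alpha,c)\in\mathcal P$, and denote the resulting pseudoconvex manifolds by $\ov Y_{\alpha,c}$.

The substitution $t\mapsto te^{-2\pi i\alpha\Im z}$ identifies $Z_\alpha$ smoothly with $Z_0$ and preserves $z$ and $\rho_0$. By Proposition~\ref{Cover}(iii) we may therefore write $\ov Y_{\alpha,c}=(M,J_{\alpha,c})$, where $M$ is a fixed smooth manifold with boundary and $J_{\alpha,c}$ depends continuously on $(\alpha,c)$. We attach a cylinder $bM\times[0,1]$ smoothly to $M$ and put $M_l=M\cup(bM\times[0,1/l])$ for $l=1,2,\dots$

\begin{proposition}\label{Rational}
Let $\alpha$ be rational. Suppose that $J_{\alpha,c}$ extends to some $M_l$ as an almost complex structure of class $C^{1,1}$ with vanishing Nijenhuis tensor. Then the function $\phi(t)=\sum c_kt^k$ continues holomorphically across some arc of the unit circle.
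\end{proposition}

\begin{proof}
By the theorem of Nijenhuis and Woolf \cite{NW}, an integrable structure of class $C^{1,1}$ has holomorphic coordinates of class $C^2$. So the interior of $M_l$ is a complex manifold $X'$ containing $\ov Y_{\alpha,c}$.

Let $|\tau|=1$. Since $\alpha$ is rational, the set $\{([z,\tau],0):z\in\C\}$ is a compact curve in $bD$. Its preimage $\Gamma_\tau$ under $\Pi$ is a smooth compact connected curve in $X'$. These curves depend continuously on $\tau$ in the $C^1$ topology, and they are pairwise disjoint for $\tau$ near $1$. By \eqref{cover}, the map $z:\Gamma_\tau\to E$ has nondegenerate critical points $q_1(\tau),q_2(\tau),q_3(\tau)$, continuous in $\tau$, with critical values
\begin{equation}\label{values}
a_1+\phi(\tau),\qquad a_2+\epsilon\tau,\qquad a_3.
\end{equation}

The coordinates of Proposition~\ref{Cover}(ii) are $C^2$ functions of the coordinates of $X'$ and are holomorphic in $Y_{\alpha,c}$. Their differentials along $\Gamma_1$ are therefore holomorphic sections of $T^*X'|_{\Gamma_1}$. The conormal bundle of $\Gamma_1$ is spanned by $dt/t$ and by the differentials of the linear fiber coordinates of $Z_\alpha\to T_\alpha$. Thus
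$$N\cong\OO\oplus\left((\wp\circ z)^*\OO(-1)\right)^{\oplus(n-2)},\qquad \dim H^0(\Gamma_1,N)=1.$$
We apply Proposition~\ref{Douady} to $\Gamma_1$. For $\tau$ near $1$ we have $\Gamma_\tau=C_{\beta(\tau)}$, where $\beta$ is continuous and injective and $\beta(1)=0$. The germ $B$ has a one-dimensional tangent space, and $0$ is not an isolated point of it. Hence $B$ is a disc.

Let $g:\mathcal C\to E$ be a smooth extension of $z|_{\Gamma_1}$. For $\tau$ near $1$ the map $g|_{\Gamma_\tau}$ is uniformly close to the holomorphic map $z|_{\Gamma_\tau}$, and hence homotopic to it. So the section $\sigma$ of Lemma~\ref{Maps} vanishes at the points $\beta(\tau)$, and therefore identically. We obtain a holomorphic map $G:\mathcal C\to E$ homotopic to $g$. On $\Gamma_\tau$ the difference $G-z$ lifts to a holomorphic function, so it is constant.

By the implicit function theorem, the points $q_j(1)$ extend to holomorphic sections $\tilde q_j$ of $\mathcal C\to B$ that consist of critical points of $G$ along the fibers. By continuity, $\tilde q_j(\beta(\tau))=q_j(\tau)$ for $\tau$ near $1$. Comparing the differences $G\circ\tilde q_j-G\circ\tilde q_3$, $j=1,2$, with \eqref{values}, we find holomorphic functions $h_1,h_2$ near $0\in B$ such that
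$$\phi(\tau)=h_1(\beta(\tau)),\qquad\tau=h_2(\beta(\tau)).$$
In particular $h_2$ is not constant, so $h_2'(\beta(\tau_0))\ne0$ for $\tau_0\ne1$ close to $1$. On an arc around $\tau_0$ we then have $\phi=h_1\circ h_2^{-1}$, which gives the continuation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Let $\mathcal P_l$ be the set of $(\alpha,c)\in\mathcal P$ for which $J_{\alpha,c}$ extends to $M_l$ as an almost complex structure with vanishing Nijenhuis tensor and with $C^{1,1}$ norm at most $l$. A sequence of such extensions has a subsequence converging in $C^1$, and the limit satisfies the same conditions. So $\mathcal P_l$ is closed in $\mathcal P$.

Let $c^*_k=e^{-\sqrt k}$ if $k$ is a power of $2$, and $c_k^*=0$ otherwise. Consider the pairs $(\alpha,c)\in\mathcal P$ in which $\alpha$ is rational and $c$ is the sum of a finitely supported sequence and a nonzero multiple of $c^*$. They are dense in $\mathcal P$. For each of them, by the Hadamard gap theorem, the unit circle is the natural boundary of $\sum c_kt^k$. By Proposition~\ref{Rational} none of these pairs lies in $\mathcal P_l$. Thus every $\mathcal P_l$ is nowhere dense.

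By the Baire theorem there is a pair $(\alpha,c)$ with irrational $\alpha$ outside all the $\mathcal P_l$. We put $\ov X=\ov Y_{\alpha,c}$. A smooth embedding of $M$ into a manifold without boundary of the same dimension extends to an embedding of some $M_l$. So a collar, or an integrable extension of class $C^{1,1}$, would place $(\alpha,c)$ in $\mathcal P_l$ for large $l$. This proves (iii).

To prove (i), let $V\to\ov X$ be a holomorphic map from a closed connected complex manifold. The holomorphic map $A$ and the pluriharmonic function $s$ are constant on $V$. Hence $t$ is constant on the universal cover of $V$. Suppose that $z:V\to E$ is not constant. Then it does not lift to a noncompact covering of $E$, so the image of $\pi_1(V)$ has finite index in $\Z+i\Z$ and contains $ki$ for some $k\ge1$. This gives $e^{2\pi ik\alpha}=1$, which is impossible. So the map $V\to\ov D$ is constant. Since $\Pi$ is finite, so is the map $V\to\ov X$.

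Finally, let $n\ge4$. Let $W$ be the manifold of pairs $(z,A)$ with $w\ne0$ and with the columns of $A$ in $\wp(z)$. Its projection to the Stein manifold $\{A\in\C^{2\times(n-2)}:w\ne0\}$ is proper and has finite fibers. So $W$ is Stein and carries a positive strictly plurisubharmonic function $\kappa$. Since $\Re w>0$ on $D$, the function $\kappa+s^2-1/\rho_0$ is defined on $D$, and it is a strictly plurisubharmonic exhaustion function. Therefore $D$ is Stein, and so is its finite cover $X$. This proves (ii).
\end{proof}

\begin{proof}[Proof of the Corollary]
Local CR embeddings are given by the coordinates of Proposition~\ref{Cover}(ii). Suppose that $e:bX\to(X',J')$ is a smooth CR embedding with $\dim X'=n$. We enlarge $\ov X$ to a smooth manifold $\widetilde X$ without boundary.

In local holomorphic coordinates the components of $e$ are smooth CR functions. They have extensions that satisfy the Cauchy--Riemann equations to infinite order along $bX$, and the Taylor series of these extensions along $bX$ are unique. The local series therefore agree on overlaps. By Borel's lemma they are the Taylor series of a smooth map $\tilde e$ from a neighborhood of $bX$ in $\widetilde X$ to $X'$.

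Along $bX$ the differential of $\tilde e$ is complex linear and its image contains a real hyperplane, so it is bijective. Hence $\tilde e^*J'$ is an integrable structure near $bX$, and it agrees with $J$ to infinite order along $bX$. The structure equal to $J$ on $\ov X$ and to $\tilde e^*J'$ outside $\ov X$ is smooth, and its Nijenhuis tensor vanishes. By the Newlander--Nirenberg theorem it defines a collar of $\ov X$, a contradiction.
\end{proof}

\begin{thebibliography}{HN2}

\bibitem[AF]{AF} A. Andreotti, G. A. Fredricks, Embeddability of real analytic Cauchy--Riemann manifolds, Ann. Scuola Norm. Sup. Pisa 6 (1979), 285--304.

\bibitem[B]{B} D. E. Barrett, Complex analytic realization of Reeb's foliation of $S^3$, Math. Z. 203 (1990), 355--361.

\bibitem[BS]{BS} C. B\u anic\u a, O. St\u an\u a\c sil\u a, Algebraic methods in the global theory of complex spaces, Wiley, 1976.

\bibitem[Ca]{Ca} D. W. Catlin, A Newlander--Nirenberg theorem for manifolds with boundary, Michigan Math. J. 35 (1988), 233--240.

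\bibitem[Ch]{Ch} S. Cho, Extension of complex structures on weakly pseudoconvex compact complex manifolds with boundary, Math. Z. 211 (1992), 105--119.

\bibitem[D]{D} A. Douady, Le probl\`eme des modules pour les sous-espaces analytiques compacts d'un espace analytique donn\'e, Ann. Inst. Fourier 16 (1966), 1--95.

\bibitem[DF]{DF} K. Diederich, J. E. Forn\ae ss, Pseudoconvex domains: an example with nontrivial Nebenh\"ulle, Math. Ann. 225 (1977), 275--292.

\bibitem[G]{G} H. Grauert, Bemerkenswerte pseudokonvexe Mannigfaltigkeiten, Math. Z. 81 (1963), 377--391.

\bibitem[He]{He} D. Heunemann, Extension of the complex structure from Stein manifolds with strictly pseudoconvex boundary, Math. Nachr. 128 (1986), 57--64.

\bibitem[Hi]{Hi} C. D. Hill, What is the notion of a complex manifold with a smooth boundary?, in: Algebraic Analysis, Vol. I, Academic Press, 1988, 185--201.

\bibitem[HJ]{HJ} N. Hanges, H. Jacobowitz, A remark on almost complex structures with boundary, Amer. J. Math. 111 (1989), 53--64.

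\bibitem[HN1]{HN1} C. D. Hill, M. Nacinovich, A collar neighborhood theorem for a complex manifold, Rend. Sem. Mat. Univ. Padova 91 (1994), 23--30.

\bibitem[HN2]{HN2} C. D. Hill, M. Nacinovich, On a complex collar neighbourhood theorem, Rend. Sem. Mat. Univ. Padova 152 (2024), 167--170.

\bibitem[J]{J} J.-P. Jouanolou, Une suite exacte de Mayer--Vietoris en $K$-th\'eorie alg\'ebrique, Lecture Notes in Math. 341, Springer, 1973, 293--316.

\bibitem[N]{N} M. Namba, On maximal families of compact complex submanifolds of complex manifolds, T\^ohoku Math. J. 24 (1972), 581--609.

\bibitem[NW]{NW} A. Nijenhuis, W. B. Woolf, Some integration problems in almost-complex and complex manifolds, Ann. of Math. 77 (1963), 424--489.

\bibitem[O1]{O1} T. Ohsawa, A Stein domain with smooth boundary which has a product structure, Publ. RIMS Kyoto Univ. 18 (1982), 1185--1186.

\bibitem[O2]{O2} T. Ohsawa, Global realization of strongly pseudoconvex CR manifolds, Publ. RIMS Kyoto Univ. 20 (1984), 599--605.

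\bibitem[U]{U} T. Ueda, On the neighborhood of a compact complex curve with topologically trivial normal bundle, J. Math. Kyoto Univ. 22 (1983), 583--607.

\end{thebibliography}

\end{document}
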